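\documentclass[a4paper,11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Sym}{\mathrm{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the non-vanishing of quadratic twists of triple product $L$-functions}
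\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for the quadratic twists of the degree eight $L$-function of three holomorphic newforms, when the associated mod $2$ Galois representation has no trivial constituent. Either every twist vanishes at the centre, or $\gg X/(\log X)^{1-\alpha}$ twists of conductor at most $X$ do not, where $\alpha>0$ is explicit. The weights and levels are arbitrary, and $\alpha=4/9$ for three elliptic curves in general position. We also give infinitely many triples for which the second alternative holds unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,f_2,f_3$ be cuspidal newforms of weights $k_i\geq 1$, levels $N_i$ and characters $\psi_i$, with $\psi_1\psi_2\psi_3=1$. Let $\pi_i$ be the unitary automorphic representation of $\GL_2(\BA)$ attached to $f_i$, where $\BA$ is the ring of ad\`eles of $\BQ$, and put $\Pi=(\pi_1,\pi_2,\pi_3)$. For a Dirichlet character $\chi$ with $\chi^2=1$, we write $L(s,\Pi\otimes\chi)$ for the triple product $L$-function of $\pi_1$, $\pi_2$ and $\pi_3\otimes\chi$. It is an Euler product of degree $8$, whose continuation and functional equation under $s\mapsto 1-s$ are due to Garrett \cite{Garrett} and to Piatetski-Shapiro and Rallis \cite{PSR}. Our concern is the size of
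$$
N_\Pi(X)=\#\{\chi \text{ quadratic of conductor at most } X:\ L(1/2,\Pi\otimes\chi)\neq 0\}.
$$
One expects the central value to be non-zero for almost every twist with root number $+1$. When the $f_i$ come from elliptic curves $E_i$, the conjecture of Beilinson and Bloch relates these values to the cycles of codimension $2$ on $E_1\times E_2\times E_3$ over quadratic fields.

For an $L$-function of degree $2$, infinitely many non-vanishing quadratic twists exist as soon as the root numbers allow it (see \cite{FH}). Lower bounds of the shape $X/(\log X)^{c}$ were found by Ono and Skinner \cite{OS}, Ono \cite{Ono}, and Kriz and Nordentoft \cite{KN}, and a proof of Goldfeld's conjecture for elliptic curves over $\BQ$ has been announced \cite{OpenAI}. Much less is known in higher degree. Analytic methods reach degree $3$ for quadratic twists \cite{BFH}, and degree $4$ if one allows all Dirichlet characters \cite{RY}. Methods based on modular symbols do not apply to the tensor product of three elliptic curves, whose Hodge numbers $1,3,3,1$ are not regular. We know of no earlier proof that $N_\Pi(X)$ is unbounded for any triple product whose $L$-function does not factor, even when $L(1/2,\Pi)\neq 0$. We shall show that, under a mild condition at $2$, a single non-zero central value forces $N_\Pi(X)$ to be within a power of $\log X$ of the expected size.

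Fix a place $\fp$ of $\Qbar\subset\BC$ above $2$, with valuation ring $\CO$ and valuation $\ord_2$, normalized by $\ord_2(2)=1$. Let $\rho_i:G_\BQ\to\GL_2(\overline{\BF}_2)$ be the semisimple representation attached to $f_i$ modulo $\fp$. Write $a_q(f_i)$ for the $q$-th Fourier coefficient of $f_i$, and for a prime $q\nmid 2N_1N_2N_3$ put
\begin{equation}\label{eq}
e_q=a_q(f_1)a_q(f_2)a_q(f_3)+\sum_{i=1}^3\psi_i(q)^{-1}a_q(f_i)^2 .
\end{equation}
The set of primes
$$
\CS=\{q\nmid 2N_1N_2N_3:\ \ord_2(e_q)=0\}
$$
is defined by a condition on the Frobenius at $q$ in a finite Galois extension of $\BQ$. It therefore has a density, which we call $\alpha$. For an odd square-free integer $M>0$, let $\chi_M$ be the Jacobi symbol $\left(\frac{\cdot}{M}\right)$.

\begin{thm}\label{Main}
Let $f_1,f_2,f_3$ be as above. Assume that
\begin{enumerate}
\item the trivial representation is not a Jordan--H\"older factor of $\rho_1\otimes\rho_2\otimes\rho_3$;
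\item $L(1/2,\Pi\otimes\chi_0)\neq 0$ for at least one character $\chi_0$ with $\chi_0^2=1$.
\end{enumerate}
Then $\alpha>0$, and there is a finite set $W$ of characters of order at most $2$ with the following property. For every product $M$ of distinct primes in $\CS$, we have $L(1/2,\Pi\otimes\chi_M\chi)\neq 0$ for some $\chi\in W$. In particular,
$$
N_\Pi(X)\gg \frac{X}{(\log X)^{1-\alpha}}\qquad (X\to\infty).
$$
\end{thm}

\begin{remark}
For three elliptic curves, $\CS$ consists of the good odd primes at which exactly one of the three traces of Frobenius is odd. In general position this gives $N_\Pi(X)\gg X/(\log X)^{5/9}$ (see Theorem \ref{ThreeCurves}). Taking $M$ prime in Theorem \ref{Main} gives infinitely many non-vanishing twists whose conductors have a bounded number of prime factors.
\end{remark}

\begin{remark}
Condition (2) cannot be omitted. If three elliptic curves have no common prime of bad reduction, then every quadratic twist of their triple product has root number $-1$, by the work of Prasad \cite{Prasad}. Condition (1) is equivalent to $\CS$ being non-empty (see Proposition \ref{Criterion}).
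\end{remark}

\begin{remark}
Deducing non-vanishing from the $2$-divisibility of a sum over a group of quadratic characters goes back to Zhao \cite{Zhao}. For modular symbols, it was combined with a Hecke relation by Cai, Li and Zhai \cite[\S\S3--4]{CLZ}. Kriz and Nordentoft \cite{KN} developed a general theory of horizontal measures which propagates one non-zero value of a degree $2$ $L$-function to many twists (see also \cite{FKK,FN}), and our Lemma \ref{Cosets} is a simple form of their structure theorem. Diagonals twisted by three subgroups in general position occur in the work of Darmon and Rotger \cite{DR} on diagonal cycles, and their link with quadratic twists is studied by Lilienfeldt \cite{Lilienfeldt}. What we supply is a system of trilinear periods, indexed by square-free integers, which satisfies an explicit Hecke relation and has bounded denominators at $2$ in all weights and levels.
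\end{remark}

The next theorem has no hypothesis on $L$-values.

\begin{thm}\label{Uncond}
Let $f_1,f_2$ be attached to elliptic curves $E_1,E_2$ over $\BQ$ such that the Galois group of $\BQ(E_1[2],E_2[2])/\BQ$ is $S_3\times S_3$. Assume that either
\begin{enumerate}
\item $k$ is a positive multiple of $4$; or
\item $k=2$, and $E_1$ and $E_2$ have a common prime of multiplicative reduction.
\end{enumerate}
Then there is a newform $f_3$ of weight $k$ and trivial character for which $\alpha>0$ and $N_\Pi(X)\gg X/(\log X)^{1-\alpha}$. In case \textup{(1)}, the level of $f_3$ can be taken to divide $N_1N_2$.
\end{thm}

\begin{remark}
One may take $E_1=X_0(11)$ and $E_2=X_0(19)$. These curves have no rational point of order $2$, and their discriminants are $-11^5$ and $-19^3$.
\end{remark}

Our results stop short of the full expectation in two ways. We do not prove that condition (2) holds whenever some twist has root number $+1$, and we do not obtain a positive proportion of non-vanishing twists. Condition (1) also excludes some natural triples, such as three elliptic curves which all have a rational point of order $2$.

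\section{Trilinear periods}

Let $B$ be a quaternion algebra over $\BQ$, possibly split, with reduced norm $\nu$. Let $G=B^\times$, and fix an invariant measure on $[G]=\BA^\times G(\BQ)\backslash G(\BA)$. When the $\pi_i$ have Jacquet--Langlands transfers $\pi_i^B$ to $G(\BA)$, put
$$
P(\varphi_1,\varphi_2,\varphi_3)=\int_{[G]}\varphi_1(g)\varphi_2(g)\varphi_3(g)\,dg\qquad(\varphi_i\in\pi_i^B).
$$
This trilinear form is invariant under right translation by $G(\BA)$. Our only link with $L$-values is Jacquet's conjecture, proved by Harris and Kudla \cite{HK1,HK2}.

\begin{thm}[Harris--Kudla]\label{HK}
Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\GL_2(\BA)$ whose central characters have trivial product. Their triple product $L$-function is non-zero at $s=1/2$ if and only if there is a quaternion algebra $B$ such that the three $\pi_i^B$ exist and $P$ does not vanish identically on $\pi_1^B\otimes\pi_2^B\otimes\pi_3^B$.
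\end{thm}

In this section and the next, we assume that $L(1/2,\Pi)\neq 0$. We fix $B$ and $\varphi_i\in\pi_i^B$ with
$$
P(\varphi_1,\varphi_2,\varphi_3)\neq 0 .
$$
If $B$ is indefinite, we identify $G(\BR)$ with $\GL_2(\BR)$ and refine this choice. By linearity, we may suppose that $\varphi_i$ has some weight $n_i$ under $\mathrm{SO}(2)$. Then $n_1+n_2+n_3=0$ and $|n_i|\geq k_i\geq 1$. Translation by $\mathrm{diag}(1,-1)\in G(\BR)$ changes the signs of all the $n_i$. After this translation, if needed, and a renumbering of the forms, we may therefore assume that
\begin{equation}\label{signs}
n_1>0,\qquad n_2>0 .
\end{equation}

Fix a maximal order $\CO_B$, and identify $\CO_B\otimes\BZ_q$ with $M_2(\BZ_q)$ when $B$ splits at $q$. Choose an open subgroup $K=\prod_q K_q$ of $\widehat{\CO}_B^\times$ which fixes the three forms $\varphi_i$, and whose elements are congruent to $1$ modulo $3$. Let $\Sigma$ be a finite set of primes containing those dividing $6N_1N_2N_3$, and such that $K_q=\GL_2(\BZ_q)$ for $q\notin\Sigma$. For $q\notin\Sigma$, define elements of $\GL_2(\BQ_q)$ by
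$$
t_{1,q}=\begin{pmatrix}q&0\\0&1\end{pmatrix},\qquad
t_{2,q}=\begin{pmatrix}1&0\\0&q\end{pmatrix},\qquad
t_{3,q}=\begin{pmatrix}q&1\\0&1\end{pmatrix}.
$$
The cosets $tK_q$ contained in $K_qt_{1,q}K_q$ correspond to the lines in $\BF_q^2$, by reducing the lattice $t\BZ_q^2$ modulo $q$. We write $t_LK_q$ for the coset belonging to the line $L$, so that the Hecke operator at $q$ is $T_q=\sum_L t_L$. The three matrices $t_{i,q}$ give three distinct lines.

\begin{lem}\label{Lines}
Let $q\notin\Sigma$, and let $P$ be an invariant trilinear form on three smooth representations of $\GL_2(\BQ_q)$. Let $v_1,v_2,v_3$ be vectors in them which are fixed by $K_q$. Suppose that $T_qv_i=\lambda_iv_i$, and that the scalar matrix $q$ acts on $v_i$ by $z_i$. Then
$$
(q^3-q)\,P(t_{1,q}v_1,t_{2,q}v_2,t_{3,q}v_3)=\Big(\lambda_1\lambda_2\lambda_3-\sum_{i=1}^3z_i^{-1}\lambda_i^2+2(q+1)\Big)P(v_1,v_2,v_3).
$$
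\end{lem}

\begin{proof}
Put $P_0=P(v_1,v_2,v_3)$, and consider the numbers $P(t_{L_1}v_1,t_{L_2}v_2,t_{L_3}v_3)$ for ordered triples of lines. The group $K_q$ acts transitively on the $q^3-q$ triples of distinct lines. Hence the sum over these triples is the left-hand side of the formula.

The sum over all triples is $\lambda_1\lambda_2\lambda_3P_0$, and the sum over those with $L_1=L_2=L_3$ is $(q+1)P_0$. The sum over those with $L_1=L_2$ is
$$
\lambda_3\sum_LP(t_Lv_1,t_Lv_2,v_3)=\lambda_3z_3^{-1}\sum_LP(v_1,v_2,(qt_L^{-1})v_3).
$$
The function $g\mapsto P(v_1,v_2,gv_3)$ is invariant under $K_q$ on both sides, so its value on $K_qt_{1,q}K_q$ is $\lambda_3P_0/(q+1)$. Each of the $q+1$ matrices $qt_L^{-1}$ lies in this double coset. The last sum is therefore $z_3^{-1}\lambda_3^2P_0$. The conditions $L_1=L_3$ and $L_2=L_3$ are treated in the same way, and the formula follows by inclusion and exclusion.
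\end{proof}

Let $m$ be a square-free positive integer with no prime factor in $\Sigma$. Put
$$
t_{i,m}=\prod_{q\mid m}t_{i,q}\in G(\BA_f),\qquad n(m)=\prod_{q\mid m}(q^3-q).
$$
Let $K(m)$ be the subgroup of $K$ whose elements are scalar modulo every prime $q\mid m$. It has index $n(m)$ in $K$. It stabilizes the lattices $t_{i,q}\BZ_q^2$, and so
\begin{equation}\label{conj}
t_{i,m}^{-1}K(m)t_{i,m}\subset K\qquad(i=1,2,3).
\end{equation}
We regard Dirichlet characters as id\`ele class characters. For each positive divisor $d$ of $m$, define
$$
\Theta_m(d)=n(m)\int_{[G]}\varphi_1(gt_{1,m})\,\varphi_2(gt_{2,m})\,\varphi_3(gt_{3,m})\,\chi_d(\nu(g))\,dg .
$$
Then $\Theta_1(1)\neq 0$. Since $(\pi_3\otimes\chi_d)^B=\pi_3^B\otimes(\chi_d\circ\nu)$, Theorem \ref{HK} shows that
\begin{equation}\label{implies}
\Theta_m(d)\neq 0\quad\Longrightarrow\quad L(1/2,\Pi\otimes\chi_d)\neq 0 .
\end{equation}

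\begin{lem}\label{Hecke}
Let $d\mid m$, and let $q\notin\Sigma$ be a prime not dividing $m$. Then
$$
\Theta_{mq}(d)=c_q(d)\,\Theta_m(d),
$$
where $c_q(d)\in\CO$ and $c_q(d)\equiv e_q \bmod\fp$. In particular, $c_q(d)$ is a unit of $\CO$ if $q\in\CS$.
\end{lem}

\begin{proof}
Put $\varepsilon=\chi_d(q)$ and $\lambda_i=q^{1-k_i/2}a_q(f_i)$. The forms
$$
v_1(g)=\varphi_1(gt_{1,m}),\qquad v_2(g)=\varphi_2(gt_{2,m}),\qquad v_3(g)=\chi_d(\nu(g))\varphi_3(gt_{3,m})
$$
are fixed by $K_q$. Their eigenvalues under $T_q$ are $\lambda_1,\lambda_2,\varepsilon\lambda_3$, and the scalar matrix $q\in\GL_2(\BQ_q)$ acts on $v_i$ by $\psi_i(q)$. As $\nu(t_{3,q})=q$, we have
$$
\Theta_m(d)=n(m)P(v_1,v_2,v_3),\qquad
\Theta_{mq}(d)=\varepsilon\,n(mq)P(t_{1,q}v_1,t_{2,q}v_2,t_{3,q}v_3).
$$
Lemma \ref{Lines} now gives the relation, with
$$
c_q(d)=\lambda_1\lambda_2\lambda_3-\varepsilon\Big(\sum_{i=1}^3\psi_i(q)^{-1}\lambda_i^2-2(q+1)\Big).
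$$
The congruence holds because $q^{1/2}\equiv\varepsilon\equiv-1\equiv 1\bmod\fp$.
\end{proof}

\section{Bounded denominators at 2}

We keep the notation of Section 2. Write $G(\BR)^+$ for the identity component of $G(\BR)$. Call a function $u:G(\BA)\to\BZ$ \emph{admissible of level $m$} if it is invariant under $G(\BQ)$ on the left, and under $\BA^\times G(\BR)^+K(m)$ on the right. For such a function, put
$$
I_m(u)=n(m)\int_{[G]}\varphi_1(gt_{1,m})\,\varphi_2(gt_{2,m})\,\varphi_3(gt_{3,m})\,u(g)\,dg .
$$
We shall prove that these numbers all lie in one finitely generated $\CO$-submodule of $\BC$. No algebraicity statement for the periods will be needed.

We first bring the integral down to level $K$. Put $t=t_{3,m}$ and $K'=t^{-1}K(m)t$, and let $s_i=t^{-1}t_{i,m}$ for $i=1,2$. By \eqref{conj}, $K'$ is a subgroup of $K$. Its index is $n(m)$, because $K'$ and $K(m)$ have the same Haar measure. The function $g\mapsto u(gt^{-1})\varphi_1(gs_1)\varphi_2(gs_2)$ is invariant under $K'$ on the right, so we may define
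\begin{equation}\label{trace}
F_{m,u}(g)=\sum_{\kappa\in K/K'}u(g\kappa t^{-1})\,\varphi_1(g\kappa s_1)\,\varphi_2(g\kappa s_2).
\end{equation}
Replacing $g$ by $gt^{-1}$ in $I_m(u)$, and using that $\varphi_3$ is fixed by $K$, we obtain
\begin{equation}\label{pairing}
I_m(u)=\int_{[G]}F_{m,u}(g)\varphi_3(g)\,dg .
\end{equation}

\begin{lem}\label{FiniteDim}
As $m$ and $u$ vary, the functions $F_{m,u}$ span a finite-dimensional complex vector space.
\end{lem}

\begin{proof}
They are all functions on $G(\BQ)\backslash G(\BA)/K$, and this space consists of finitely many orbits of $G(\BR)^+$. If $B$ is definite, the restriction of $F_{m,u}$ to each orbit is a sum of matrix coefficients of the finite-dimensional representation $\pi^B_{1,\infty}\otimes\pi^B_{2,\infty}$. This proves the lemma in that case.

Suppose that $B$ is indefinite, and let $\delta$ be the lowering operator. By \eqref{signs}, the form $\varphi_i$ is killed by $\delta^{j_i+1}$ for $i=1,2$, where $j_i=(n_i-k_i)/2$. Hence $F_{m,u}$ has weight $n=n_1+n_2$, and it is killed by $\delta^{j_1+j_2+1}$ by the Leibniz rule. It is invariant under the positive scalars in $G(\BR)$. Each $\delta^jF_{m,u}$ is bounded, since cusp forms are bounded. Now filter the span of the $F_{m,u}$ by the kernels of the powers of $\delta$. The operator $\delta^j$ embeds $\ker\delta^{j+1}/\ker\delta^j$ into the space of holomorphic modular forms of weight $n-2j$ and level $K$, which has finite dimension.
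\end{proof}

\begin{lem}\label{Values}
There is a dense subset $\mathcal{D}$ of $G(\BA)$ such that, for each $x\in\mathcal{D}$ and $i=1,2$, the set
$$
\{\varphi_i(xs):\ s\in G(\BA_f) \text{ has component at } 2 \text{ in } K_2\}
$$
is contained in a finitely generated $\CO$-submodule of $\BC$.
\end{lem}

\begin{proof}
For a given $x$, the functions on $G(\BA)$ with this property form a complex vector space. It is therefore enough to write $\varphi_i$ as a linear combination of such functions. Put $k=k_i$.

\smallskip
\emph{The definite case.} We take $\mathcal{D}=G(\BA)$. Fix an isomorphism $B\otimes\Qbar\cong M_2(\Qbar)$, and let $r=\Sym^{k-2}\otimes\nu^{1-k/2}$ be the resulting matrix representation of $G(\BR)$. The form $\varphi_i$ is a linear combination of coordinates of functions
$$
g\longmapsto r(g_\infty)^{-1}\Phi(g_f),
$$
where $\Phi:G(\BA_f)/K\to\BC^{k-1}$ satisfies $\Phi(\gamma g)=r(\gamma)\Phi(g)$ for $\gamma\in G(\BQ)$. The matrices $r(\gamma)$ have algebraic entries, and $G(\BQ)\backslash G(\BA_f)/K$ has a finite set of representatives $y_j$. So we may take $\Phi$ with values in $\Qbar^{\,k-1}$.

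Write $x_fs=\gamma y_j\kappa$, with $\gamma\in G(\BQ)$ and $\kappa\in K$. Looking at the components at $2$, we see that $\gamma$ lies in a compact subset of $G(\BQ_2)$ independent of $s$. The coordinates of $\Phi(x_fs)=r(\gamma)\Phi(y_j)$ thus lie in $2^{-c}\CO$ for some $c$ independent of $s$, as required.

\smallskip
\emph{The indefinite case.} Let $Y$ be the modular or Shimura curve of level $K$, without cusps, regarded as a curve over $\Qbar$. It classifies abelian surfaces $A_y$ with an action of $\CO_B$ and a level structure. Let $\CH$ be the first relative de Rham cohomology of the universal surface, and put $n=n_i$. We use the following standard dictionary (see \cite{Katz,Harris,Brooks}).
\begin{enumerate}
\item[(a)] An element $x\in G(\BA)$ determines a point $y\in Y(\BC)$. Through the complex uniformization and the Hodge decomposition of $A_y$, it also determines a linear form $\ell_x$ on the fibre $\CH_y^{\otimes n}$.
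\item[(b)] A holomorphic cusp form of weight $k$ is an algebraic section of $\CH^{\otimes k}$. Up to a constant, the raising operator is induced by the Gauss--Manin connection and the Kodaira--Spencer isomorphism, both of which are defined over $\Qbar$.
\item[(c)] Let $s$ be as in the lemma, and let $y'$ be the point determined by $xs$. There is a prime-to-$2$ quasi-isogeny $\iota:A_y\to A_{y'}$ such that $\ell_{xs}$ is $\ell_x\circ\iota^*$ multiplied by a half-integral power of $|\nu(s)|_\BA$.
\end{enumerate}
The multiplier in (c) is a unit of $\CO$. By \eqref{signs} and (b), $\varphi_i$ is a linear combination of functions $x\mapsto\ell_x(\sigma(y))$, where $\sigma$ is a section of $\CH^{\otimes n}$ defined over $\Qbar$. Fix such a section.

Call $y\in Y(\Qbar)$ \emph{good} if $A_y$ extends to an abelian scheme over $\CO$. Its de Rham cohomology then gives a free $\CO$-module $\Lambda_y$ of finite rank spanning $\CH_y^{\otimes n}$. We claim that there is an integer $c$ such that
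\begin{equation}\label{bounded}
\sigma(y)\in 2^{-c}\Lambda_y\quad\text{for all good } y .
\end{equation}
The universal surface has a principal polarization and a full level $3$ structure. These define a finite morphism from $Y$ to the generic fibre of the corresponding Siegel moduli scheme over $\CO$. That scheme is of finite type, so it is covered by finitely many affine open sets $\mathrm{Spec}\,R$ on which the de Rham bundle is free. Over such an open set, the coordinates of $\sigma$ are integral over $R[1/2]$. After multiplication by one sufficiently large power $2^c$, they are integral over $R$, for each of these open sets. A good point gives an $\CO$-point of the Siegel scheme, and this lies in one of the open sets because $\CO$ is local. Since $\CO$ is integrally closed, \eqref{bounded} follows.

Let $\mathcal{D}$ be the set of $x$ for which $y$ is a CM point. It is dense, and CM points are good. For $x\in\mathcal{D}$, the points $y'$ in (c) are again CM points. The quasi-isogeny $\iota$ extends to the abelian schemes over $\CO$, and $\iota^*\Lambda_{y'}=\Lambda_y$ because it is prime to $2$. By (c) and \eqref{bounded}, all the values $\ell_{xs}(\sigma(y'))$ lie in the finitely generated module $2^{-c}\ell_x(\Lambda_y)$.
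\end{proof}

Let $V_m$ be the set of positive divisors of $m$, viewed as a group under multiplication modulo squares.

\begin{thm}\label{Integrality}
There is a finitely generated $\CO$-submodule $\CL$ of $\BC$, independent of $m$, which contains every $I_m(u)$. Consequently, for every $m$ we can write
$$
\Theta_m(d)=\sum_{\eta}b_m(\eta)\,\eta(d)\qquad(d\in V_m),
$$
where $\eta$ runs over the characters of $V_m$, and $b_m(\eta)\in\CL$.
\end{thm}

\begin{proof}
The functions in the space of Lemma \ref{FiniteDim} are continuous, so the evaluations at the points of $\mathcal{D}$ span its dual. By \eqref{pairing}, there are therefore finitely many $x_j\in\mathcal{D}$ and $\beta_j\in\BC$, independent of $m$ and $u$, with
$$
I_m(u)=\sum_j\beta_jF_{m,u}(x_j).
$$
The elements $\kappa s_1$ and $\kappa s_2$ in \eqref{trace} have their components at $2$ in $K_2$. Let $\CL_{1,j}$ and $\CL_{2,j}$ be the modules given by Lemma \ref{Values} at $x_j$. Then $F_{m,u}(x_j)$ lies in their product, and we may take $\CL=\sum_j\beta_j\CL_{1,j}\CL_{2,j}$.

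For each $g\in G(\BA)$, the map $d\mapsto\chi_d(\nu(g))$ is a character of $V_m$. Let $u_\eta$ be the characteristic function of the set of $g$ for which this character is $\eta$. The reduced norm of an element of $K(m)$ is a unit at every prime, and a square modulo every prime dividing $m$. The reduced norm is also a square on $\BA^\times$ and positive on $G(\BR)^+$. Thus $u_\eta$ is admissible of level $m$, and we take $b_m(\eta)=I_m(u_\eta)$.
\end{proof}

\section{Non-vanishing of twists}

We now combine the Hecke relation with Theorem \ref{Integrality}. The following lemma isolates the counting argument (compare \cite[\S2]{KN}).

\begin{lem}\label{Cosets}
Let $V$ be a group of exponent $2$, and let $v:V\to\BR_{\geq0}\cup\{\infty\}$ be a function with $v(1)<\infty$. Suppose that, for each finite subgroup $U$ of $V$, there is a function $\theta:U\to\CO$ such that
$$
\ord_2(\theta(d))=v(d)\quad(d\in U),\qquad\sum_{d\in U}\theta(d)\in|U|\,\CO .
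$$
Then $V$ has a finite subgroup $U_0$, every coset of which contains an element $d$ with $v(d)\leq v(1)$.
\end{lem}

\begin{proof}
Consider the finite subgroups $U$ such that $v(d)>v(1)$ for all $d\neq 1$ in $U$. The trivial group is one of them. For any of them, the sum of the $\theta(d)$ has valuation exactly $v(1)$, and so $|U|\leq 2^{v(1)}$. Let $U_0$ be one of largest order. The coset $U_0$ contains $1$. If $M\notin U_0$, then $U_0\cup MU_0$ is a larger subgroup, so it contains some $d\neq 1$ with $v(d)\leq v(1)$. This $d$ must lie in $MU_0$.
\end{proof}

It costs nothing to treat several triples at once, and to impose local conditions on the twists.

\begin{thm}\label{Simultaneous}
Let $\Pi_1,\dots,\Pi_h$ be triples as in the Introduction, with $L(1/2,\Pi_j)\neq 0$ for every $j$. Assume that the intersection $\CS_0$ of their sets $\CS$ has density $\alpha_0>0$, and let $T$ be a finite set of places of $\BQ$. Then there is a finite set $W$ of characters of order at most $2$ with the following property. For every product $M$ of distinct primes in $\CS_0$, some $\chi\in\chi_MW$ is locally trivial at all places in $T$ and satisfies
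$$
L(1/2,\Pi_j\otimes\chi)\neq 0\qquad(1\leq j\leq h).
$$
The number of such characters $\chi$ of conductor at most $X$ is $\gg X/(\log X)^{1-\alpha_0}$.
\end{thm}

\begin{proof}
Apply Sections 2 and 3 to each $\Pi_j$, obtaining $\Sigma_j$, $\Theta^{(j)}_m$ and $\CL_j$. A finitely generated torsion-free module over a valuation ring is free. Hence there is an $\CO$-linear map $p_j:\CL_j\to\CO$ which does not vanish on the non-zero element $\Theta^{(j)}_1(1)$.

Let $V$ be the group of square-free products of primes in $\CS_0$, under multiplication modulo squares. Let $\Sigma_0$ be the union of the $\Sigma_j$ and the primes in $T$. For $m\in V$ prime to $\Sigma_0$, and $d\mid m$, put
$$
\theta_m(d)=\prod_{j=1}^hp_j\big(\Theta^{(j)}_m(d)\big)\in\CO .
$$
By Lemma \ref{Hecke}, $\theta_m(d)$ is a unit multiple of $\theta_d(d)$. Thus $v(d)=\ord_2(\theta_m(d))$ does not depend on $m$, and $v(1)<\infty$.

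By Theorem \ref{Integrality}, each factor of $\theta_m$ is an $\CO$-linear combination of characters of $V_m$, and so the same is true of $\theta_m$. The sum of a character over a subgroup $U$ is $0$ or $|U|$. It follows that
$$
\sum_{d\in U}\theta_m(d)\in|U|\,\CO\qquad\text{for every subgroup } U \text{ of } V_m .
$$

Let $V'$ consist of those $d\in V$ which are prime to $\Sigma_0$, and for which $\chi_d$ is locally trivial at all places in $T$. It is a subgroup of finite index in $V$. Each finite subgroup of $V'$ lies in some $V_m$ as above, so Lemma \ref{Cosets} applies to $V'$ and yields a finite subgroup $U_0$. Let $R$ be a set of representatives for $V/V'$, and put $W=\{\chi_w: w\in RU_0\}$. For any $M\in V$, there is then some $w\in RU_0$ such that $d=Mw$ lies in $V'$ and $v(d)$ is finite. All the $\Theta^{(j)}_d(d)$ are non-zero, and \eqref{implies} proves the first assertion.

The map $M\mapsto d$ is at most $|W|$-to-one, and $d\leq CM$ for a constant $C$. The set $\CS_0$ is given by a Frobenius condition, so the number of $M\in V$ with $M\leq X$ is asymptotic to a positive multiple of $X/(\log X)^{1-\alpha_0}$ (see \cite[\S2]{Serre1}). This gives the lower bound.
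\end{proof}

\section{The residual representation}

In this section we determine when $\CS$ has positive density, and then prove the two theorems of the Introduction. For $q\nmid 2N_1N_2N_3$, a Frobenius element at $q$ has trace $a_q(f_i)$ and determinant $\psi_i(q)$ modulo $\fp$ in $\rho_i$. In particular, the three determinants have trivial product.

\begin{prop}\label{Criterion}
A prime $q\nmid 2N_1N_2N_3$ lies in $\CS$ if and only if $1$ is not an eigenvalue of the Frobenius at $q$ on $\rho_1\otimes\rho_2\otimes\rho_3$. Moreover, the following are equivalent:
\begin{enumerate}
\item $\CS$ is non-empty;
\item $\alpha>0$;
\item the trivial representation is not a Jordan--H\"older factor of $\rho_1\otimes\rho_2\otimes\rho_3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma\in G_\BQ$, and let $w_i$ be the unique square root of $\det\rho_i(\sigma)$ in $\overline{\BF}_2$. Then $w_1w_2w_3=1$. Write the eigenvalues of $\rho_i(\sigma)$ as $w_ix_i$ and $w_ix_i^{-1}$. The eigenvalues on the tensor product are the eight elements $x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}$. Put $y_i=x_i+x_i^{-1}$. If $\sigma$ is a Frobenius at $q$, the reduction of \eqref{eq} is
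$$
y_1y_2y_3+y_1^2+y_2^2+y_3^2=\big(y_3+x_1x_2+x_1^{-1}x_2^{-1}\big)\big(y_3+x_1x_2^{-1}+x_1^{-1}x_2\big).
$$
This vanishes exactly when $x_3$ is one of the four elements $x_1^{\pm1}x_2^{\pm1}$, which proves the first assertion. Chebotarev's theorem now shows that (1) and (2) are equivalent, and it is clear that (1) implies (3).

Suppose that $\CS$ is empty. By Chebotarev's theorem, every $\sigma$ has the eigenvalue $1$ on the tensor product. After inverting some of the $x_i$, we have $x_1x_2x_3=1$, and the eight eigenvalues become
$$
1,\ 1,\ x_1^{\pm2},\ x_2^{\pm2},\ x_3^{\pm2}.
$$
These are also the eigenvalues of $\sigma$ on
$$
\mathbf{1}\oplus\mathbf{1}\oplus\bigoplus_{i=1}^3\rho_i^{(2)}\otimes(\det\rho_i)^{-1},
$$
where $\rho_i^{(2)}$ is obtained by squaring the matrix entries of $\rho_i$. By the Brauer--Nesbitt theorem, this representation has the same Jordan--H\"older factors as $\rho_1\otimes\rho_2\otimes\rho_3$. So (3) fails.
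\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Proposition \ref{Criterion} gives $\alpha>0$. Replacing $f_3$ by the newform attached to $\pi_3\otimes\chi_0$ does not change $\rho_3$, and changes $\CS$ by only finitely many primes. Apply Theorem \ref{Simultaneous} to the new triple, with $h=1$. Multiply the resulting set $W$ by $\chi_0$, and by the finite group generated by the $\chi_q$ for those primes $q$ which were removed from $\CS$. The new set has the required property. The lower bound follows from that of Theorem \ref{Simultaneous}, since multiplication by $\chi_0$ changes conductors by a bounded factor.
\end{proof}

For Theorem \ref{Uncond}, we need to know that condition (1) of Theorem \ref{Main} holds whatever the third form may be.

\begin{lem}\label{AnyThird}
Let $f_1,f_2$ be as in Theorem \ref{Uncond}. Then $\CS$ is non-empty for every newform $f_3$ of trivial character.
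\end{lem}

\begin{proof}
Suppose not. The three determinants are trivial, and in the notation above every $\sigma$ satisfies $x_3\in\{x_1^{\pm1}x_2^{\pm1}\}$. In particular, $\rho_3$ maps the kernel of $\rho_1\times\rho_2$ to a group of unipotent matrices. This is a normal $2$-subgroup of the image of the semisimple representation $\rho_3$, and so it is trivial. Hence $\rho_3$ factors through $S_3\times S_3$.

The restriction of $\rho_3$ to $A_3\times A_3$ is $\xi\oplus\xi^{-1}$, for a character $\xi=(\xi_1,\xi_2)$. If $\sigma$ has order $3$ in one factor and is trivial in the other, then $x_3$ has order $3$. Thus $\xi_1$ and $\xi_2$ are both non-trivial. Conjugation by a transposition in the first factor must preserve the set $\{\xi,\xi^{-1}\}$. However, it sends $\xi$ to $(\xi_1^{-1},\xi_2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Uncond}]
By Lemma \ref{AnyThird}, Proposition \ref{Criterion} and Theorem \ref{Main}, it is enough to find $f_3$ with $L(1/2,\Pi)\neq 0$.

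In case (1), write $k=4+2r$, so that $r\geq0$ is even. Let $D=\frac{1}{2\pi i}\frac{d}{dz}$. The Rankin--Cohen bracket
$$
F=\sum_{j=0}^r(-1)^j\binom{r+1}{r-j}\binom{r+1}{j}\,D^jf_1\cdot D^{r-j}f_2
$$
is a cusp form of weight $k$ on $\Gamma_0(N_1N_2)$. It is unchanged if the powers of $D$ are replaced by the iterated Maass--Shimura operators (see \cite[\S5.2]{Zagier}). Its ad\`elic lift is thus a finite sum of products of a vector in $\pi_1$ and a vector in $\pi_2$. The second Fourier coefficient of $F$ is the coefficient of $T^r$ in $(1-T^2)^{r+1}$, which is non-zero because $r$ is even. Hence $F$ is not orthogonal to the representation $\pi_3$ of some newform $f_3$ of weight $k$, trivial character and level dividing $N_1N_2$. Since $\pi_3$ is stable under complex conjugation, $P$ does not vanish on $\pi_1\otimes\pi_2\otimes\pi_3$. Theorem \ref{HK}, with $B$ split, gives $L(1/2,\Pi)\neq 0$.

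In case (2), let $B$ be ramified at $\infty$ and at a common prime of multiplicative reduction. Choose $\varphi_1\in\pi_1^B$ and $\varphi_2\in\pi_2^B$ which are non-zero at the identity. Their product is a non-zero function on $[G]$, fixed by $G(\BR)$ and by an open subgroup of $G(\BA_f)$. It is orthogonal to $\chi\circ\nu$ for every $\chi$ with $\chi^2=1$. Indeed, $\pi_2$ is not a quadratic twist of $\pi_1$, because $\rho_1\not\cong\rho_2$. By the Jacquet--Langlands correspondence, $\varphi_1\varphi_2$ therefore has a non-zero component in $\pi_3^B$, for some newform $f_3$ of weight $2$ and trivial character. Theorem \ref{HK} applies again.
\end{proof}

\section{Applications}

We end by making Theorem \ref{Main} explicit for some $L$-functions attached to elliptic curves.

\subsection{Products of three elliptic curves}

\begin{thm}\label{ThreeCurves}
Let $\Pi$ be attached to elliptic curves $E_1,E_2,E_3$ over $\BQ$, and assume that $L(1/2,\Pi\otimes\chi_0)\neq0$ for some $\chi_0$ with $\chi_0^2=1$.
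\begin{enumerate}
\item If $E_1$ has no point of order $2$ over $\BQ(E_2[2],E_3[2])$, then $\alpha>0$ and $N_\Pi(X)\gg X/(\log X)^{1-\alpha}$.
\item If none of the curves has a rational point of order $2$, and their discriminants are independent in $\BQ^\times/\BQ^{\times2}$, then $N_\Pi(X)\gg X/(\log X)^{5/9}$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $a_i=a_q(f_i)$. Then $e_q\equiv a_1a_2a_3+a_1+a_2+a_3\bmod 2$, which is odd if and only if exactly one $a_i$ is odd. Also, $a_i$ is odd if and only if the Frobenius at $q$ has order $3$ on $E_i[2]$.

In case (1), the $2$-division cubic of $E_1$ is irreducible over $\BQ(E_2[2],E_3[2])$. So some element of $G_\BQ$ has order $3$ on $E_1[2]$ and acts trivially on $E_2[2]$ and $E_3[2]$. Hence $\alpha>0$.

In case (2), the image of $G_\BQ$ in $S_3^3$ surjects onto each factor, and onto $(S_3/A_3)^3$. Its Sylow $3$-subgroup is a subgroup of $A_3^3$ which surjects onto each factor, and which is stable under inversion of any one coordinate. It is therefore all of $A_3^3$, and the image is $S_3^3$. Hence
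$$
\alpha=3\cdot\frac13\cdot\Big(\frac23\Big)^2=\frac49 .
$$
In both cases we conclude by Proposition \ref{Criterion} and Theorem \ref{Main}.
\end{proof}

\subsection{Symmetric squares}

Let $\pi$ and $\pi'$ be attached to elliptic curves $E$ and $E'$ over $\BQ$, with $\Gal(\BQ(E[2],E'[2])/\BQ)=S_3\times S_3$. For $\Pi=(\pi,\pi,\pi')$ we have
$$
L(s,\Pi\otimes\chi)=L(s,\Sym^2\pi\times(\pi'\otimes\chi))\,L(s,\pi'\otimes\chi),
$$
and both factors are holomorphic at $s=1/2$. Here $\CS$ consists of the good odd primes at which the trace of Frobenius is even for $E$ and odd for $E'$, so $\alpha=2/9$. Consequently, if both factors are non-zero at $s=1/2$ for one $\chi$ with $\chi^2=1$, then both are non-zero for $\gg X/(\log X)^{7/9}$ quadratic characters of conductor at most $X$.

\subsection{Elliptic curves over icosahedral quintic fields}

Forms of weight one give examples in which condition (1) of Theorem \ref{Main} is automatic. We write $E^\chi$ for the twist of an elliptic curve $E$ by a quadratic character $\chi$.

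\begin{thm}
Let $F$ be a quintic field which is not totally real, and whose Galois closure has group $A_5$. Let $E$ be an elliptic curve over $\BQ$ such that $L(E/F,s)/L(E/\BQ,s)$ is non-zero at $s=1$. Then, for $\gg X/(\log X)^{3/5}$ quadratic characters $\chi$ of conductor at most $X$,
$$
\ord_{s=1}L(E^\chi/F,s)=\ord_{s=1}L(E^\chi/\BQ,s).
$$
\end{thm}

\begin{proof}
Let $r$ and $r'$ be the two irreducible $2$-dimensional representations of the binary icosahedral group $\widetilde{A}_5$. Their tensor product is the irreducible $4$-dimensional representation of $A_5$. By Tate's lifting theorem (see \cite[\S6]{Serre2}), the map $G_\BQ\to A_5$ lifts to a continuous homomorphism to $(\widetilde{A}_5\times\BC^\times)/\{\pm1\}$. Composing with $(g,z)\mapsto z\,r(g)$ and $(g,z)\mapsto z^{-1}r'(g)$, we obtain irreducible Artin representations $\tau$ and $\tau'$ whose determinants are inverse to each other. They are odd, because complex conjugation is non-trivial in $A_5$. By Khare and Wintenberger \cite[\S10]{KW}, they come from newforms $f_2$ and $f_3$ of weight one.

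Let $f_1$ be the newform of $E$. Then $L(s-1/2,\Pi\otimes\chi)$ equals $L(E^\chi/F,s)/L(E^\chi/\BQ,s)$, up to finitely many Euler factors which are finite and non-zero at $s=1$. If $\sigma$ has order $5$ in $A_5$, its eigenvalues on $\tau\otimes\tau'$ are the primitive fifth roots of unity. Its eigenvalues on $E[2]$ have order $1$ or $3$. So $\sigma$ does not have the eigenvalue $1$ on $\rho_1\otimes\rho_2\otimes\rho_3$. As $24$ of the $60$ elements of $A_5$ have order $5$, Proposition \ref{Criterion} gives $\alpha\geq 2/5$, and Theorem \ref{Main} applies.
\end{proof}

\end{document}
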